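# Finite-time blow-up for Kirchhoff's string equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unforced Kirchhoff equation
$$u_{tt}=\Big(1+\int_0^\pi u_x^2\,dx\Big)u_{xx},\qquad u(t,0)=u(t,\pi)=0,$$
has smooth solutions that blow up in finite time. The data can be taken in any Gevrey class of order greater than one, and such data are dense in the energy space. The same holds on every bounded domain, on closed manifolds, on $\mathbb R^d$, and with an arbitrary continuous damping term $b(t)u_t$.

## 1. Introduction

Let $A$ be a nonnegative self-adjoint operator on a real Hilbert space $H$. Consider
$$u''+b(t)u'+m(|A^{1/2}u|^2)Au=0. \tag{1}$$
Kirchhoff's model is $m(s)=m_0+m_1s$ with $m_0,m_1>0$.

**Known results.** For $b=0$, Bernstein [3] proved local existence for Sobolev data and global existence for analytic data. The problem is locally well posed in $D(A^{3/4})\times D(A^{1/4})$ [2]. Global existence is also known for quasi-analytic data [17], spectral-gap data [10], small decaying data on $\mathbb R^d$ [6, 13], and the special nonlinearity $(m_0+m_1s)^{-2}$ [19]. Whether all smooth solutions of Kirchhoff's model are global has been open since Bernstein's paper; see [14] for a recent account.

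For $\varepsilon u''+(1+t)^{-p}u'+m(|A^{1/2}u|^2)Au=0$ with $0\le p\le1$, solutions are global when $\varepsilon$ is small in terms of the data; see Ghisi and Gobbino [9] and the references there. That paper records as open the cases of large $\varepsilon$, of $p>1$, and of no damping.

The strongest negative result is also due to Ghisi and Gobbino [11, 12]. They construct a special non-monotone $m$ with a heteroclinic connection between two simple modes. From it they deduce blow-up for an abstract equation **with an external force**.

**The new result.** We use no force, the physical nonlinearity, and the physical operators. Assume
$$\operatorname{dist}\big(k,\operatorname{spec}A^{1/2}\big)=o(k)\qquad(k\to\infty). \tag{S}$$
This holds for $-\Delta$ on $\mathbb R^d$. By Weyl's law it also holds on closed manifolds and, with Dirichlet conditions, on bounded domains.

**Theorem 1.** *Assume (S). Let $m(s)=m_0+m_1s$ with $m_0,m_1>0$, and let $b$ be continuous on $[0,\infty)$, possibly zero. Let $\theta\in(0,1)$, $\delta>0$ and $(\bar u_0,\bar u_1)\in D(A^{1/2})\times H$. Then there are $T\in(0,\delta)$ and a solution $u$ of (1), belonging to $C^2([0,T);D(A^s))$ for every $s$, such that:*

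1. *$u(0),u'(0)\in D(\exp(rA^{\theta/2}))$ for some $r>0$;*
2. *$(u(0),u'(0))$ is within $\delta$ of $(\bar u_0,\bar u_1)$ in $D(A^{1/2})\times H$;*
3. *for every $s>0$ there is $c_s>0$ with*
$$|A^{s+1/2}u(t)|+|A^su'(t)|\ge c_s(T-t)^{-2s/(1-\theta)},\qquad 0\le t<T.$$

*Moreover, a fixed positive amount of energy escapes to infinite frequency, so $(u,u')$ has no strong limit in the energy space as $t\to T$.*

By local uniqueness, these data have no global solution in the well-posedness class. The range of $\theta$ is sharp, since $\theta=1$ is Bernstein's analytic case. Dividing by $\varepsilon$ shows that global existence for arbitrary data fails in all three open cases of [9]. Our data can have arbitrarily small energy. We make no claim about data small in $D(A)\times D(A^{1/2})$.

**Method.** Section 3 shows that the two-mode system has a horseshoe at arbitrarily small energies. We avoid estimating the separatrix splitting by continuing analytically to negative rest tension, where a Hénon map appears. Section 4 uses the horseshoe as a switch that moves all the energy out of one mode and into higher ones. Section 5 chains infinitely many such transfers into an exact solution.

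A cascade through geometrically growing frequencies was proposed in [11]. Steering slow variables by a horseshoe is an idea from Arnold diffusion, in particular from Gelfreich and Turaev [8]. Hénon limits are familiar from the theory of homoclinic tangencies. Fourier-side positivity, used in Lemma 4, is in the spirit of Albert [1]. Unstable simple modes were studied in [4, 7].

## 2. Finite systems and standard tools

Fix $\theta\in(0,1)$. For $0\le\kappa<1$ and finitely many frequencies $\omega_i>0$, consider
$$\dot x_i=\omega_iy_i,\qquad \dot y_i=-\omega_i\,c\,x_i,\qquad c=1-2\kappa+2\kappa|x|^2, \tag{2}$$
on the energy level
$$\mathcal E:=|y|^2+(1-2\kappa)|x|^2+\kappa|x|^4=1-\kappa .$$
Write $\zeta_i=(x_i,y_i)$. The system is Hamiltonian and odd. Multiplying all frequencies by a constant only rescales time. For $0<\kappa<1/2$ it is a rescaled finite-mode Kirchhoff equation.

A *connection* is a heteroclinic or homoclinic orbit between hyperbolic periodic orbits of a return map. We use the following standard facts [5, 15, 18].

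**(H1)** Hyperbolic periodic orbits, compact pieces of their invariant manifolds, and transverse connections persist under $C^1$-small perturbations. They depend analytically on parameters if the map does. Transverse connections $O_1\to O_2\to O_3$ yield a nearby transverse connection $O_1\to O_3$.

**(H2)** A transverse homoclinic orbit to a fixed point lies in a nearby locally maximal hyperbolic set, conjugate to a mixing subshift of finite type. The shadowing lemma holds in this set, and any two of its periodic orbits are transversally connected.

**(H3)** Suppose a linear difference or differential equation is asymptotic at $\pm\infty$ to hyperbolic periodic equations with equal unstable dimensions. Then it has an exponential dichotomy on the whole line if and only if it has no nonzero bounded solution. For the variational equation of a connection, this is transversality. Under a dichotomy, bounded forcing gives a unique bounded solution, with a linear bound. In continuous time, uniformly locally integrable forcing suffices.

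**(H4)** Dichotomies persist, with uniform constants and nearby splittings, under small perturbations. They also persist under concatenation of long pieces, drawn from a finite family, whose splittings nearly agree at the junctions.

We also use an elementary consequence of adapted norms. Let a periodic sequence in $SL_2(\mathbb R)$ have monodromy of spectral radius $e^\mu$, and let $\varepsilon>0$. For every sufficiently close sequence, products over $n$ periods and their inverses have norm at most $C_\varepsilon e^{(\mu+\varepsilon)n}$. If $\mu>0$, vectors in a narrow unstable cone grow at least like $C^{-1}e^{(\mu-\varepsilon)n}$. The same holds backward in the stable cone.

Along a solution of (2), a mode of frequency $k$ and infinitesimal amplitude obeys the *test equation*
$$\dot x=ky,\qquad \dot y=-kc(t)x. \tag{3}$$

**Lemma 2.** *Let $\kappa<1/2$ and fix a connection. Among the $k>0$ for which (3) is hyperbolic over both limiting orbits, all but countably many give a dichotomy along the connection.*

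*Proof.* For an exceptional $k$, (H3) gives an exponentially decaying solution of $\ddot x+k^2cx=0$. Such solutions with distinct $k$ are orthogonal in the separable space $L^2(\mathbb R,c\,dt)$. ∎

## 3. A horseshoe at small energy

Take two modes with frequencies $1,q$ and positions $x,\xi$:
$$\ddot x+cx=0,\qquad \ddot\xi+q^2c\,\xi=0,\qquad c=1-2\kappa+2\kappa(x^2+\xi^2).$$
The *simple mode* $P$ is $\xi=0$, $x=X(t)=\operatorname{cn}t$. Here the Jacobi functions have parameter $\kappa$ and quarter period $K$. Along $P$ the coefficient is $c_P=1-2\kappa\operatorname{sn}^2t$.

On the section $\{\dot x=0,\ x>0\}$ use the coordinates $z=(\xi,p)$, where $p=\dot\xi$. One *step* consists of flowing to the next zero of $\dot x$ and changing the sign of all variables. This defines an odd analytic map $F$ near $0$, reversed by $(\xi,p)\mapsto(-\xi,p)$.

Let $M_k(z)$ be minus the transfer matrix of (3) over the step starting at $z$. For a periodic orbit $O$ of $F$, let $\mu_O(k)$ be the logarithm of the spectral radius of the product of the $M_k$ over one period. It is continuous in $k$. For $\kappa<1/2$, Gronwall's inequality applied to $x^2+y^2$ and to $cx^2+y^2$ gives
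$$0\le\mu_O(k)\le C_O\min(1,k). \tag{4}$$

Over the step from $z$, define
$$\alpha(z)=\big[\eta/x\big]_{\rm start}^{\rm end},\qquad \beta(z)=\int(\dot x^2+cx^2)\,dt=2\int\dot x^2dt,$$
where $\eta$ is any solution of $\ddot\eta+c\eta=0$ with $x\dot\eta-\dot x\eta=1$. We shall see that $\alpha(0)<0<\beta(0)$. Let $(1,k_+)$ be the first instability interval of (3) along $P$, described in §3.1.

**Proposition 3.** *There are arbitrarily small $\kappa>0$, and $q\in(1,k_+)$, for which $F$ has a transverse homoclinic orbit $(z_n)$ to $0$ with*
$$D:=\sum_{n\in\mathbb Z}\Big(\frac{\beta(z_n)}{\beta(0)}-\frac{\alpha(z_n)}{\alpha(0)}\Big)\ne0, \tag{5}$$
*and for which*
$$\int_q^{k_+}\mu_P(k)\frac{dk}{k^{1+\theta}}>\int_{k_+}^\infty\mu_P(k)\frac{dk}{k^{1+\theta}}. \tag{6}$$

The proof uses the whole range $0<\kappa<1$.

### 3.1. Linear theory

Let $f_1,f_2$ solve $\ddot f+k^2c_Pf=0$ with data $(1,0)$ and $(0,1)$ at $t=0$. Define the principal eigenvalue $k_+$ by
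$$k_+^{-2}=\max_{f(0)=0}\ \int_0^Kc_Pf^2\Big/\int_0^K\dot f^2 .$$
It is the first positive zero of $k\mapsto\dot f_2(K)$. It is simple and analytic in $\kappa$.

The function $\operatorname{sn}$ is a positive solution on $(0,K]$ of $\ddot f+(c_P+\kappa)f=0$, with $\dot f(K)=0$. Since $c_P\le1$, this gives $k_+^2\ge1+\kappa$.

For $k\le k_+$ we have $f_2>0$ on $(0,K]$. The first zero of $k\mapsto f_1(K)$ is the simple zero $k=1$, with eigenfunction $X$. Any further eigenfunction has an interior zero, so Sturm separation gives $f_1(K)<0$ for $1<k\le k_+$.

Since $c_P$ is even, the standard formula for Hill's equation [16] gives
$$DF(0)=\begin{pmatrix}\Delta&-2f_2\dot f_2\\-\sigma&\Delta\end{pmatrix},\qquad \Delta=1-2f_1\dot f_2,\qquad\sigma=2f_1\dot f_1,$$
evaluated at $t=K$ and $k=q$. Thus for $1<q<k_+$ we have $\Delta=\cosh h$ with $h=\mu_P(q)>0$. At $q=k_+$ we have $\sigma=-2f_1/f_2>0$. At $k=1$ we get $\alpha(0)=-2f_2\dot f_2<0$.

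For $0<\kappa<1/2$, Hill's theory shows that $M_k(0)$ is elliptic for $0<k<1$. At $\kappa=0$, both $f_1(K)$ and $\dot f_2(K)$ equal $\cos(\pi k/2)$. Hence, as $\kappa\to0$,
$$k_+-1\asymp\kappa,\qquad \sigma|_{q=k_+}\asymp\kappa,\qquad \mu_P(k)\asymp\sqrt{(k-1)(k_+-k)}\ \text{ on }(1,k_+). \tag{7}$$

As $\kappa\to1$, $c_P$ converges locally uniformly to $2\operatorname{sech}^2t-1$. It is at most $-1/2$ on $[0,K]$ outside a fixed bounded interval. So the variational problem converges to the one on the half-line, and
$$k_+\to q_*=\tfrac12(3+\sqrt{17}).$$
Indeed, the positive half-line eigenfunction is $\operatorname{sech}^{q_*}t\,\tanh t$, because $2q_*^2=(q_*+1)(q_*+2)$.

### 3.2. The cubic coefficient

Let $\nu$ be the coefficient of $p^3$ in the first component of $F$. We claim that
$$\nu\ge C^{-1}\kappa\qquad\text{at }q=k_+,\text{ uniformly for }0<\kappa<1. \tag{8}$$

Put $x=\sqrt I\cos\vartheta$ and $\dot x=-\sqrt I\sin\vartheta$. Then $\dot\vartheta=\partial_I\mathcal E$, which equals $(1-\kappa+\kappa X^4)/I>0$ along $P$. Solve the energy relation for $I=I_0+I_2+I_4+\cdots$, where $I_l$ is homogeneous of degree $l$ in $(\xi,p)$. Then
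$$\frac{d\xi}{d\vartheta}=-\frac{q^2}2\partial_pI,\qquad\frac{dp}{d\vartheta}=\frac{q^2}2\partial_\xi I .$$
With $\dot\vartheta$ evaluated along $P$,
$$\dot\vartheta I_2=-(q^{-2}p^2+c_P\xi^2),\qquad \dot\vartheta I_4=-\kappa(I_2\cos^2\vartheta+\xi^2)^2 .$$

At $q=k_+$, the solution $\psi=f_2$ satisfies $\psi(2K)=0$ and $\dot\psi(2K)=-1$. Integrate the derivative of $\xi\dot\psi-p\psi$ over $0\le\vartheta\le\pi$ and use Euler's identity. This gives $\nu=-2q^2\int_0^\pi I_4(\psi,\dot\psi)\,d\vartheta$, that is,
$$\nu=2\kappa q^2\int_0^{2K}\Big(\psi^2-\frac{(q^{-2}\dot\psi^2+c_P\psi^2)X^2}{1-\kappa+\kappa X^4}\Big)^2dt .$$
The integrand equals $q^{-4}$ at $t=0$ and is equicontinuous there, because $k_+$ is bounded. This proves (8).

### 3.3. The limit $\kappa\to1$

Let $q$ be near $q_*$ and put $\rho=e^{-qK}$. Start a solution at $t=-K$ with
$$x=0,\qquad\xi=\rho(a_1+a_2),\qquad\dot\xi=q\rho(a_1-a_2).$$
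We allow complex $|a_1|,|a_2|\le1$. Since $1-\kappa\sim16e^{-2K}$ and $q>1$, the energy relation gives
$$v_*:=\dot x(-K)=(1+o(1))\sqrt{1-\kappa}.$$
Duhamel's formula reads
$$x(t)=v_*\sinh(t+K)-\int_{-K}^t\sinh(t-s)\,(c+1)x\,ds,$$
$$\xi(t)=a_1e^{qt}+a_2e^{-q(t+2K)}-q\int_{-K}^t\sinh\big(q(t-s)\big)\,(c+1)\xi\,ds .$$

On bounded sets for the norm $\sup e^{-t}|x|+\sup e^{-qt}|\xi|$ we have $c+1=O(e^{2t})$. So these equations define a uniform contraction on $[-K,-t_*]$, for a large fixed $t_*$. By dominated convergence and uniqueness, the solutions converge locally uniformly to the solution with $\kappa=1$, $K=\infty$ and free terms $2e^t$, $a_1e^{qt}$. The limit does not depend on $a_2$, and for $a_1=0$ it is $x=\operatorname{sech}t$.

For $(a_1,a_2)$ in a small fixed complex ball, continue to the zero of $\dot x$ near $t=0$. Let $(\Xi,\Pi)(a_1,a_2)$ be the value of $(\xi,p)$ there. These odd holomorphic functions converge uniformly to functions of $a_1$ alone. Time reversal about $-K$ exchanges $a_1$ and $a_2$, so
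$$F:\ \big(-\Xi(a_2,a_1),\Pi(a_2,a_1)\big)\longmapsto\big(\Xi(a_1,a_2),\Pi(a_1,a_2)\big). \tag{9}$$

Let subscripts denote derivatives at the origin. Conservation of the Wronskian and the trace of (9) give
$$\Xi_1\Pi_2-\Xi_2\Pi_1=-2q\rho^2,\qquad \Xi_1\Pi_1-\Xi_2\Pi_2=-2q\rho^2\Delta. \tag{10}$$
Here $\Xi_2,\Pi_2\to0$ and $(\Xi_1,\Pi_1)\to(\psi_q(0),\dot\psi_q(0))$, where $\psi_q\sim e^{qt}$ at $-\infty$ solves the limiting linear equation.

For fixed $q$ slightly below $q_*$, both limits are nonzero, so $\Delta\to\infty$. Consequently, for any fixed $h_1>0$, the largest $q<k_+$ with $h=h_1$ exists for $\kappa$ near $1$ and tends to $q_*$.

**The limit map.** Let $(\kappa,q)\to(1,q_*)$ with $\Delta$ convergent, and put $\varpi=\dot\psi_{q_*}(0)\ne0$. By (10),
$$\rho^{-2}(\Xi_1,\Xi_2)\to(2q_*/\varpi)(-\Delta,1).$$
Rescale $a_1,a_2,p$ by $\rho$, and $\xi$ by $\rho^3$. By Cauchy's estimates, the only nonlinear term that survives is the $a_1^3$ term of $\Xi$. Both sides of (9) converge to polynomial automorphisms in $(a_1,a_2)$. Hence the rescaled $F$ converges, locally uniformly on $\mathbb C^2$, to the map $(\xi_0,p_0)\mapsto(\xi_1,p_1)$ given by
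$$\xi_0=C_1(\Delta p_0-p_1)-C_3p_0^3,\qquad \xi_1=-C_1(\Delta p_1-p_0)+C_3p_1^3 .$$
Here $C_1=2q_*/\varpi^2>0$, and $C_3$ does not depend on $\Delta$. Taking $q=k_+$ gives $2C_3=\lim\nu>0$, by (8).

After a constant rescaling of $p$, the orbits of this map are the solutions of the cubic Hénon recurrence
$$u_{n+1}+u_{n-1}=2\Delta u_n-u_n^3. \tag{11}$$
The line $\xi_0=0$ corresponds to $u_1=u_{-1}$.

**The functions $\alpha$ and $\beta$.** Regard them as even holomorphic functions of $(a_1,a_2)$ on the fixed ball.

Take $\eta(-K)=-1/v_*$ and $\dot\eta(-K)=0$. Then $-v_*^2\eta$ solves the same linear Volterra equation as $x$, with $\cosh$ in place of $\sinh$ in the free term. So it has the same limit as $x$. Using both halves of the step, $(1-\kappa)\alpha\to-2$ uniformly.

Next, $\beta\to\beta_*(a_1)+\beta_*(a_2)$. Here $\beta_*(a)=2\int\dot x^2$ is taken along the limiting solution, from $-\infty$ to its turning point. Translate that point to $t=0$ and write $x=X+a^2\chi+O(a^4)$, now with $X=\operatorname{sech}$. With $\mathcal L=\partial_t^2-1+6X^2$,
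$$\mathcal L\chi=-2X\psi_{q_*}^2,\qquad\dot\chi(0)=0,\qquad\mathcal L(t\dot X)=2\ddot X .$$
The $a^2$ coefficient of $\beta_*$ is therefore
$$4\int_{-\infty}^0\dot X\dot\chi=-2\int_{-\infty}^0\chi\,\mathcal L(t\dot X)=4\int_{-\infty}^0t\dot XX\psi_{q_*}^2<0 .$$
By Cauchy's estimates there is $C_2>0$ such that, for real $a_1,a_2=O(\rho)$,
$$\frac\beta{\beta(0)}-\frac\alpha{\alpha(0)}=-(C_2+o(1))(a_1^2+a_2^2). \tag{12}$$

### 3.4. An analytic family of homoclinic orbits

For small $\delta_0>0$, let $\mathcal R$ be the set of $(\kappa,q)$ with $0<\kappa<1$ and
$$0<k_+-q<\delta_0\kappa,\qquad \max_{[q,k_+]}\mu_P<\delta_0\kappa .$$
This set is open and connected. Introduce coordinates $(u,v)$ by
$$p=\frac h{\sqrt{\sigma\nu}}\,u,\qquad\xi=-\frac{h^2}{\sigma\sqrt{\sigma\nu}}\,v .$$
We claim that $\sigma,\nu>0$ on $\mathcal R$ and that
$$F(u,v)=(u,v)+h\big[(v,\ u-u^3)+o(1)\big] \tag{13}$$
in $C^1$ on bounded sets, uniformly on $\mathcal R$ as $\delta_0\to0$.

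It suffices to check this along sequences with $\delta_0\to0$ and $\kappa$ convergent. Suppose first that $\lim\kappa<1$. Since $F=\mathrm{id}$ at $(\kappa,q)=(0,1)$, the map $(F-\mathrm{id})/\kappa$ is analytic in $z$, $\kappa$ and $(q-1)/\kappa$, including at $\kappa=0$. By §3.1 and (8), $\sigma/\kappa$ and $\nu/\kappa$ have positive limits. Hence $p=O(h/\kappa)$ and $\xi=O(h^2/\kappa^2)$. The linear terms and $\nu p^3$ give the main term of (13), and all other terms are $O(h^2/\kappa)$. If $\kappa\to1$, the same computation applies after the rescaling of §3.3.

By (13), $F^{\lfloor1/h\rfloor}$ is $C^1$-close to the time-one map of $\ddot u=u-u^3$. So the positive branch of the unstable curve of $F$ follows the homoclinic loop of that equation. It first meets $\{v=0\}$, transversally, at a point $z_0$ near $(\sqrt2,0)$. By reversibility, $z_0$ is homoclinic.

By (H1), the point $z_0$ and the slope $du/dv$ of the unstable curve there are real analytic on $\mathcal R$. The stable curve is the reflection of the unstable one, so the orbit is transverse exactly when this slope is nonzero. The sum $D$ is also analytic on $\mathcal R$, since it converges geometrically for nearby complex parameters.

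For small $h$, the same description applies to (11) with $\Delta=\cosh h$.

**Lemma 4.** *For small $h>0$, this homoclinic orbit of (11) is transverse.*

*Proof.* Write (11) as $Lu=u^3$, where $L$ has Fourier symbol $\omega(t)=2\cosh h-2\cos t$. Let $\mathcal K\subset\ell^2(\mathbb Z)$ be the closed convex cone of sequences $u$ such that both $u$ and $\hat u$ are nonnegative, even, and nonincreasing away from $0$ (on $\mathbb Z$ and $[-\pi,\pi]$ respectively). Products and convolutions preserve these properties. Both $1/\omega$ and the kernel $e^{-h|n|}/(2\sinh h)$ of $L^{-1}$ have them. Hence $u\mapsto L^{-1}u^3$ preserves $\mathcal K$.

Maximize $\sum u_n^4$ over $u\in\mathcal K$ with $\|u\|_L^2:=\langle Lu,u\rangle\le1$. A maximizer exists, because monotonicity gives $u_n^2\le C/(1+|n|)$. Put $w=L^{-1}u^3/\|L^{-1}u^3\|_L$. Convexity and Cauchy–Schwarz give
$$\sum w_n^4-\sum u_n^4\ge4\langle u^3,w-u\rangle\ge0 .$$
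Maximality forces equality, and so $w=u$. A multiple of $u$, still denoted $u$, is thus a positive solution of (11) in $\mathcal K$.

This solution is symmetric and nondecreasing for $n\le0$. Beyond its first crossing of $\{v=0\}$, the unstable curve follows the half of the loop on which $u$ decreases. So this solution is the orbit of $z_0$.

If it were not transverse, there would be a nonzero decaying solution of $Lw=3u^2w$ with $w_0=0$. Such a $w$ is odd, and
$$\omega\hat w=\mathcal T\hat w:=3\hat u*\hat u*\hat w .$$
Since $\hat u*\hat u$ is symmetric decreasing, $\mathcal T$ acts on odd functions through a symmetric nonnegative kernel on $(0,\pi)^2$. Thus $\omega|\hat w|\le\mathcal T|\hat w|$ on $(0,\pi)$.

Let $g(t)=t\hat u(t)$ on $(-\pi,\pi)$. Let $U$ be the triple convolution on $\mathbb R$ of $\hat u\mathbf 1_{(-\pi,\pi)}$, with the same normalization of measure as on the circle. For $0<t<\pi$,
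$$\omega\hat u=\sum_{|l|\le1}U(t+2\pi l),\qquad\mathcal Tg=\sum_{|l|\le1}(t+2\pi l)\,U(t+2\pi l).$$

The function $\hat u$ is analytic, nonnegative and monotone, hence positive on $(-\pi,\pi)$. So it is a superposition of indicators of symmetric intervals, including intervals arbitrarily close to $(-\pi,\pi)$. It follows that $U$ is strictly decreasing on $(0,3\pi)$. Therefore
$$\mathcal Tg-\omega g=2\pi\big(U(2\pi+t)-U(2\pi-t)\big)<0 .$$
This gives the contradiction
$$\int_0^\pi\omega|\hat w|g\le\int_0^\pi|\hat w|\,\mathcal Tg<\int_0^\pi\omega|\hat w|g .\qquad∎$$

### 3.5. Proof of Proposition 3

Fix a small $h_1<\delta_0$. Let $\kappa\to1$, taking for $q$ the largest value below $k_+$ with $h=h_1$. By §3.3, these parameters eventually lie in $\mathcal R$. For them the orbit is transverse by Lemma 4 and (H1), and $D<0$ by (12).

So neither analytic function vanishes identically on the connected set $\mathcal R$. Transversality and (5) therefore hold on a dense open subset of $\mathcal R$.

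By (7), for a small fixed $\delta_1$ and all small $\kappa$, the set $\mathcal R$ contains the strip $\delta_1\kappa<k_+-q<2\delta_1\kappa$. There the left side of (6) is at least $C^{-1}\kappa^2$. It remains to show that the right side is $O(\kappa^3)$.

In (3) along $P$, put $Z=c_P^{1/4}x-ic_P^{-1/4}y$. Use the time $s\in[0,\pi]$ proportional to $\int_0^t\sqrt{c_P}$. Then
$$\frac{dZ}{ds}=i\tilde kZ+f(s)\bar Z,\qquad\tilde k=(1+O(\kappa))k,\qquad f=-\tfrac\kappa2\sin2s+O(\kappa^2).$$
Uniformly in $k$, the transfer map is
$$Z\mapsto e^{i\pi\tilde k}\Big(Z+\bar Z\int_0^\pi fe^{-2i\tilde ks}ds\Big)+O(\kappa^2|Z|).$$
Its trace is $2\cos\pi\tilde k+O(\kappa^2)$. So beyond the first instability interval, $\mu_P>0$ requires $|\tilde k-n|\le C\kappa$ for an integer $n\ge2$. For such $k$ the integral is $O(\kappa^2)$, and hence $\mu_P=O(\kappa^2)$. The right side of (6) is thus at most $C\kappa^3\sum n^{-1-\theta}$. ∎

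## 4. Complete transfer of energy

Fix $\kappa<1/8$ and $q$ as in Proposition 3. Let $\Lambda$ be the hyperbolic set given by (H2).

**Proposition 5.** *There are $\lambda>1$, $\varsigma>0$ and a periodic orbit $Q\subset\Lambda$ with the following properties.*

*(i) In the system with frequencies $(\lambda^{-1},1,q)$, both $Q$ and the simple mode $P^-$ of frequency $\lambda^{-1}$ are hyperbolic, and there is a transverse connection $P^-\to Q$. In the system $(1,q)$ there is a transverse connection $Q\to P$.*

*(ii) We have $q\lambda<k_+$. None of the numbers $\lambda^d,q\lambda^d$ with $d\in\mathbb Z\setminus\{0\}$ equals $1$ or $k_+$. At those lying in $(1,k_+)$, $\mu_Q>0$.*

*(iii) With all sums over $d\ge1$, and for $r\in\{1,q\}$,*
$$\sum_{r\lambda^d<k_+}\frac{\mu_P(r\lambda^d)}{\lambda^{\theta d}}>\sum_{r\lambda^d>k_+}\frac{\mu_P(r\lambda^d)}{\lambda^{\theta d}}+\varsigma\sum\frac{\mu_Q(r\lambda^d)}{\lambda^{\theta d}}, \tag{14}$$
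$$\mu_Q(\lambda^{-1})>\sum\mu_Q(\lambda^{-1-d})\lambda^{\theta d}, \tag{15}$$
$$\mu_P(q)>\varsigma\sum\mu_Q(q\lambda^{-d})\lambda^{\theta d}. \tag{16}$$

*Proof.* For large $l$, let $Q^{(l)}\subset\Lambda$ be the orbit of period $2l$ that shadows $z_{-l},\dots,z_{l-1}$. The shadowing error is exponentially small in $l$.

**Step 1: a slow pendulum.** Put $\lambda^{-1}=1-\epsilon^2$. Label the modes of frequencies $\lambda^{-1}$ and $1$ by $0$ and $1$. Near the turning points use the section $x_0y_0+x_1y_1=0$, on which
$$(x_0,x_1)=r(\sin\phi,\cos\phi),\qquad(y_0,y_1)=\frac Lr(\cos\phi,-\sin\phi).$$
The energy determines $r>0$, so $(z,\phi,L)$ are coordinates.

When $\epsilon=0$ the system is rotation invariant, and a step is
$$(z,\phi,L)\mapsto\big(F(z)+O(L^2),\ \phi+\alpha(z)L+O(L^3),\ L\big).$$
In general $L=x_1y_0-x_0y_1$ satisfies $\dot L=\epsilon^2(y_0y_1+cx_0x_1)$. Put $L=\epsilon\ell$ and $w=(\phi,\ell)$. A step becomes
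$$(z,w)\mapsto\big(F(z),\ w+\epsilon V(z,w)\big)+O(\epsilon^2),\qquad V=\big(\alpha(z)\ell,\ \beta(z)\sin\phi\cos\phi\big). \tag{17}$$
The error is in $C^2$, for $z$ near $\Lambda$ and bounded $w$. The set $w=0$ is the invariant two-mode system. The orbit $P^-$ is $z=0$, $w=w_-:=(\pi/2,0)$.

Fix $O=Q^{(l)}$ with $l$ large, of period $N$, and a point $o\in O$. The $N$-th iterate of (17) has the same form, with $F^N$ and $V_N=\sum_{i<N}V(F^iz,w)$. The fields $V_P=V_N(0,\cdot)$ and $V_O=V_N(o,\cdot)$ are pendulum fields $(\bar\alpha\ell,\bar\beta\sin\phi\cos\phi)$ with $\bar\alpha<0<\bar\beta$. Call their ratios $|\bar\alpha|/\bar\beta$ respectively $r_P$ and $r_O$. By (5), $r_P\ne r_O$.

**Step 2: switching between two pendulums.** We construct a schedule of switches between $V_P$ and $V_O$. It will use $V_P$ for all negative times and be eventually periodic. Its flow will have a transverse connection $\bar w(t)$ from $w_-$ to $0$.

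For the periodic part, use each field in turn for a quarter of the period of its linearization at $0$. The derivative of the period map at $0$ is
$$-\operatorname{diag}\big(\sqrt{r_O/r_P},\ \sqrt{r_P/r_O}\big),$$
which is hyperbolic. Its local stable curve $\mathcal S$ crosses all small level curves of $H_P=\sin^2\phi+r_P\ell^2$ transversally.

The field $V_P$ conserves $H_P$, and an unstable separatrix of $w_-$ lies in $\{H_P=1,\ |\phi|<\pi/2\}$. The derivative of $H_P$ along $V_O$ is a nonzero multiple of $\ell\sin\phi\cos\phi$. It takes both signs on this separatrix and on each closed level curve around $0$.

So following $V_P$ and then briefly $V_O$ lowers $H_P$. On levels in $(0,1)$ the possible decrease is locally bounded below. Finitely many switches therefore take a point of the separatrix to an arbitrarily small positive level. Then follow $V_P$ to $\mathcal S$ and start the periodic schedule.

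If the transported separatrix is tangent to $\mathcal S$, first insert one more full turn of $V_P$. The pendulum period has nonzero derivative with respect to the energy. So this turn shears the tangent line along the level curve and removes the tangency.

**Step 3: realizing the schedule.** Let $o(t)\in\{0,o\}$ encode the schedule. Take $\epsilon$ small, with the eventual period an integer multiple of $\epsilon$. By (H2) there is an orbit $\bar z_n\in\Lambda$ of $F^N$ for which $|\bar z_n-o(\epsilon n)|$ decays exponentially in the distance from $n$ to the switching indices, uniformly in $\epsilon$. It tends to $0$ in the past and to a periodic orbit $Q'$ in the future.

Let $\mathcal Y$ be the space with norm $\sup_t\int_t^{t+1}|f|$, and let $\mathcal W=\{w\in C_b(\mathbb R):\dot w\in\mathcal Y\}$. After linear interpolation in $w$, orbits of the $N$-th iterate are the solutions in $\ell^\infty\times\mathcal W$ of
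$$z_{n+1}-F^N(z_n)=O(\epsilon^2),\qquad\dot w(t)-V_N(z_n,w(\epsilon n))=O(\epsilon),\qquad n=\lfloor t/\epsilon\rfloor .$$
The right sides are the remainders from (17), evaluated at $(z_n,w(\epsilon n))$.

The pair $(\bar z,\bar w)$ solves this system up to $O(\epsilon)$ in $\ell^\infty\times\mathcal Y$. Note that
$$\|w(\cdot)-w(\epsilon\lfloor\cdot/\epsilon\rfloor)\|_{\mathcal Y}\le C\epsilon\|w\|_{\mathcal W}.$$
So the linearization is $O(\epsilon)$-close to a bounded block triangular operator. Its diagonal blocks are the variational operators along $\bar z$ and $\bar w$. These have uniformly bounded inverses, by hyperbolicity of $\Lambda$ and by Step 2 with (H3). Second derivatives are uniformly bounded.

The inverse function theorem gives a true orbit within $O(\epsilon)$. It is unique in a ball of radius independent of $\epsilon$, and its variational equation has no nonzero bounded solution.

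Apply the same argument to the constant schedule and to the purely periodic one. Their exact orbits are $P^-$ and $Q'\times\{0\}$, which are therefore hyperbolic. Both have unstable dimension two, because the return map is symplectic. By local uniqueness, all limits of translates of our orbit at $-\infty$ and $+\infty$ are these two orbits.

We have thus found a transverse connection $P^-\to Q'$. By (H1), it exists for an open set of $\lambda$ accumulating at $1$.

**Step 4: choosing $Q$.** For $0<k<1$ the matrix $M_k:=M_k(0)$ is elliptic, so the limit
$$S_k=\lim_{l\to\infty}M_k^{-l}M_k(z_{l-1})\cdots M_k(z_{-l})M_k^{-l}$$
exists. The monodromy of (3) over $Q^{(l)}$ has trace $\operatorname{tr}(S_kM_k^{2l})+o(1)$.

For $k=1-\epsilon^2$, use the coordinates $w$. By (17), $M_k(z)$ becomes $I+\epsilon B(z)+O(\epsilon^2)$, where $B=\begin{pmatrix}0&\alpha\\\beta&0\end{pmatrix}$ and the error is in $C^1$. Hence
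$$S_k=I+\epsilon\sum_n\big(B(z_n)-B(0)\big)+o(\epsilon),$$
$$[S_k,M_k]=-\epsilon^2\alpha(0)\beta(0)D\operatorname{diag}(1,-1)+o(\epsilon^2)\ne0 .$$

Choose a basis in which $M_k$ is a rotation, and let $R_\psi$ denote rotation by $\psi$. For $S\in SL_2(\mathbb R)$, the function $\psi\mapsto\operatorname{tr}(SR_\psi)$ is a sinusoid. Its amplitude exceeds $2$ unless $S$ is a rotation. So for $k=\lambda^{-1}$ some angle gives a trace greater than $2\cosh\mu_0$, with $\mu_0>0$. For every $k\in(0,1)$ some angle gives trace zero.

The rotation angle $\vartheta(k)\in(0,\pi)$ of $-M_k$ is analytic on $(0,1)$. As $k\to0$ it is asymptotic to a positive multiple of $k$. Letting $\lambda\to\infty$ shows that the functions $\pi,\vartheta(\lambda^{-1}),\vartheta(\lambda^{-2}),\dots$ are linearly independent. By analyticity, their values are rationally independent for all but countably many $\lambda>1$.

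Choose such a $\lambda$, close to $1$, in the open set of Step 3. Exclude also the countably many values for which a number in (ii) equals $1$ or $k_+$, or is exceptional for $(z_n)$ in Lemma 2. By (H4), (ii) then holds for $Q^{(l)}$ for all large $l$. By (6) and convergence of Riemann sums, (14) holds with $\varsigma=0$.

For $k\le1/2$, the matrix $M_k$ is conjugate to a rotation by a matrix of uniformly bounded condition number. Also $M_k(z)-M_k=O(k|z|)$, and $\sum_{z\in Q^{(l)}}|z|$ is bounded in $l$. Therefore $\mu_{Q^{(l)}}(k)\le Ck$, uniformly in $l$. Fix $d_0$ so that the terms $d>d_0$ in (15) sum to less than $\mu_0/2$ for all large $l$.

By Kronecker's theorem there are arbitrarily large $l$ with $\mu_{Q^{(l)}}(\lambda^{-1})>\mu_0$ and with the frequencies $\lambda^{-1-d}$, $1\le d\le d_0$, elliptic over $Q^{(l)}$. Take $Q=Q^{(l)}$. Then (15) holds. By (4), inequalities (14) and (16) hold for small $\varsigma>0$.

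**Step 5: conclusion.** By (H2), $F$ has transverse connections $Q'\to Q\to P$. They do not change if $\lambda$ is now varied, and all the properties obtained so far are open in $\lambda$.

In the three-mode system, the variational equation along $Q'\to Q$ is the direct sum of that of $F$ and of (3) with $k=\lambda^{-1}$. By Lemma 2, a small change of $\lambda$ makes this connection transverse in the three-mode system. By (H1), the chain $P^-\to Q'\to Q$ gives (i). ∎

## 5. The cascade

### 5.1. The itinerary

Take frequencies
$$k_j=\lambda^j(1+a_j),\qquad q_j=q\lambda^j(1+a_j'),$$
where $(a_j,a'_j)$ is a small periodic sequence chosen below. We name modes by their frequencies. Let $P_j$ be the simple mode $k_j$, and let $Q_j$ be the continuation of $Q$ in the modes $k_j,q_j$. Put $N_j=\lceil\lambda^{\theta j}\rceil$.

*Stage $j$* consists of four segments.

| Segment | Length | Active modes |
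|---|---|---|
| 1. Connection $P_{j-1}\to Q_j$ | bounded in $j$ | $k_{j-1},k_j,q_j$ |
| 2. Wait at $Q_j$ | $\lceil\varsigma N_j\rceil$ periods | $k_j,q_j$ |
| 3. Connection $Q_j\to P_j$ | bounded in $j$ | $k_j,q_j$ |
| 4. Wait at $P_j$ | $N_j$ steps | $k_j$ |

The connections are truncated far out in their tails. Modes that are not active are called *dormant*.

Given $J>j_0$, the itinerary is the wait at $P_{j_0}$ followed by stages $j_0+1,\dots,J$. It involves the mode $k_{j_0}$ and the modes $k_j,q_j$ for $j_0<j\le J$. Number its steps by $n$.

**Coordinates.** In the interior of segment 1 we use the section from Step 1 of Section 4. Elsewhere we use $\{y_{k_j}=0,\ x_{k_j}>0\}$, where $k_j$ is the current main mode. The energy determines $r$ or $x_{k_j}$. The remaining coordinates form two planar *slots* for each $j_0<j\le J$:

- The *main slot* contains $\zeta_{k_j}$ before segment 1 of stage $j$, then $(\phi,L)$ in the interior of that segment, and $\zeta_{k_{j-1}}$ afterwards.
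- The *auxiliary slot* always contains $\zeta_{q_j}$.

Let $\bar Z_n$ be the itinerary in these coordinates. Its dormant slots are zero.

**Windows.** Each slot has an interval of steps called its *window*. If the slot initially contains the mode $\omega$, its window begins with the first wait $P_l$ of the itinerary for which $\omega/k_l<k_+$. The window of the $j$-th main slot ends with the wait $Q_j$. That of the $j$-th auxiliary slot ends with the last wait $P_l$ for which $q_j/k_l>1$.

A window spans boundedly many stages and contains all the steps at which its slot is active. By Proposition 5, a slot is hyperbolic during every wait in its window.

**Choice of $(a_j,a_j')$.** We require that each dormant slot have a dichotomy along each connection in its window. Take the period of $(a_j,a_j')$ larger than twice the span of a window. There are then finitely many conditions, and each is open. Each is also dense by Lemma 2, because the dormant frequency can be varied independently of the active ones. So all can be met by an arbitrarily small sequence.

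Take it so small that the connections and (ii) persist. We also require that (14)–(16) hold with a fixed margin when every exponent is replaced by its perturbed value. This is possible by (4) and continuity.

### 5.2. Exact solutions along the itinerary

Let $\omega_i$ run through the frequencies above, and let $\tilde\omega_i$ be any numbers with $\tilde\omega_i/\omega_i\to1$. Consider the finite system
$$\dot x_i=\tilde\omega_iy_i,\qquad\dot y_i=-\tilde\omega_icx_i-b(t)y_i,\qquad c=1-2\kappa+2\kappa|x|^2+g(t). \tag{18}$$
Here $g$ belongs to the compact convex set
$$\mathcal G=\{g\in C[0,\tau]:\ g(0)=0,\ \operatorname{Lip}g\le G\}.$$
The function $g$ will account for the rest of the solution of (1). The energy $\mathcal E_g=\mathcal E+g|x|^2$ satisfies
$$\dot{\mathcal E}_g=\dot g|x|^2-2b|y|^2. \tag{19}$$

**Proposition 6.** *There is $c_0>0$ with the following property. Given $G$, choose successively $\rho$ small, the truncated connections long, $\tau$ small and $j_0$ large. Let $J>j_0$, and let $\mathcal N:\mathcal G\times\{|\zeta|\le2\}\to\mathcal G$ be continuous.*

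*Then (18) has a solution with $g=\mathcal N(g,\zeta(0))$ that follows the itinerary. More precisely, there are times $0=t_0<t_1<\dots\le\tau/2$, with $t_{n+1}-t_n\asymp1/k_j$ in stage $j$, at which $(-1)^n\zeta(t_n)$ lies on the $n$-th section. Its energy $e_n$ and its coordinates $Z_n$ satisfy:*

*(a) $|e_n-(1-\kappa)|\le\rho^2$;*

*(b) within its window, each slot of $Z_n-\bar Z_n$ has norm at most $\rho$;*

*(c) outside its window, a slot containing the mode $\omega_i$ has norm at most $\exp(-c_0\omega_i^\theta)$.*

*All constants are independent of $J$.*

*Proof.* Truncate the connections so that the jumps of the itinerary are at most $\rho^2$. Let $\mathcal C$ be the set of all tuples $(g,(t_n,e_n,Z_n)_n)$ with $g\in\mathcal G$ and $t_n\in[0,\tau/2]$ that satisfy (a)–(c). It is compact and convex. We construct a continuous self-map of $\mathcal C$ whose fixed points are the desired solutions.

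**Step 1: single steps.** Given a point of $\mathcal C$, start (18) at time $t_n$ from the state with coordinates $Z_n$ and energy $\mathcal E_g=e_n$. Suppose step $n$ belongs to stage $j$. For $j_0$ large, (b) and (c) give
$$\sum_{i\ \rm dormant}(1+\omega_i/k_j)|\zeta_i|^2\le C\rho^2 .$$

Consider a time interval of length $O(1/k_j)$. As long as $|\dot c|\le C'k_j$, each quantity $cx_i^2+y_i^2$ changes by a bounded factor. The dormant modes then contribute $O(\rho^2k_j)$ to $\dot c$, while the active ones contribute at most $Ck_j$ by the energy bound. For $\rho$ small, a continuity argument gives $|\dot c|\le C'k_j$ on the whole interval.

Take $\tau$ small and $j_0$ large. In the time $k_jt$, the active modes then solve an $O(\rho^2)$ perturbation of (2). They reach the next section transversally after a time $\asymp1/k_j$. Let $\Psi_n$ be the active coordinates of the endpoint, after the sign change. Let $A_n$ be the derivative at $\bar Z_n$ of the corresponding step of (2). Then
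$$\Psi_n=\bar Z_{n+1}+A_n(Z_n-\bar Z_n)+f_n,\qquad|f_n|\le C\rho^2. \tag{20}$$

Each dormant mode is multiplied by a matrix $M_{i,n}$, the signed transfer matrix of its linear equation along this step. As in (4),
$$\|M_{i,n}^{\pm1}\|\le\exp\big(C\min(1,\omega_i/k_j)\big). \tag{21}$$
For any fixed $R$ and $R^{-1}\le\omega_i/k_j\le R$, the matrix $M_{i,n}$ is within $C_R\rho$ of the test matrix along the itinerary. All these objects depend continuously on the point of $\mathcal C$.

**Step 2: the map.** Let the new $g$ be $\mathcal N(g,\zeta(0))$, where $\zeta(0)$ is the initial state of step $0$. Let the new $t_n$ be the sum of the durations of the preceding steps. Let the new $e_n$ be $1-\kappa$ plus the sum of their energy increments.

The total duration is at most $C\sum_{j\ge j_0}\lambda^{(\theta-1)j}$, which is less than $\tau/2$ for large $j_0$. By (19), the new energies satisfy (a) when $\tau$ is small.

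To define the new coordinates $\bar Z_n+W_n$, consider on the windows the linear equations
$$W_{n+1}=A_nW_n+f_n\quad\text{(active slots)},\qquad W_{n+1}=M_{i,n}W_n\quad\text{(dormant slots)}. \tag{22}$$
Extend each slot to all $n\in\mathbb Z$ by repeating the unperturbed hyperbolic matrices of the first and last waits of its window.

The system splits into four-dimensional blocks, one for each $j$. Each block is an $O(\rho)$ perturbation of a concatenation of long pieces from a finite family. Every piece has a dichotomy, by Proposition 5 and §5.1. The splittings nearly agree at the junctions, because along a connection they converge to those of the limiting periodic orbits.

By (H3) and (H4), there is a unique bounded solution. It depends continuously on the point of $\mathcal C$, and each of its slots is bounded by $C\rho^2\le\rho$. Keep this solution on the windows, so that (b) holds. Outside the windows, redefine it by continuing forward and backward with the true matrices $M_{i,n}$.

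**Step 3: the new coordinates satisfy (c).** Fix $j$. We first estimate a slot before its window. It then contains $k_j$ or $q_j$; put $r=1$ or $r=q$ accordingly. In the sums below, exponents are understood to have their perturbed values from §5.1.

Boundedness of the extended solution at $-\infty$ places the slot on the unstable line at the start of its window. Until the slot becomes active, its equation is homogeneous, so it stays in the unstable cone. When it becomes active, its size is at most $\rho$. Count only its growth during the waits $P_{j-d}$. The logarithm of its size at the start of the window is then at most
$$-N_j\Big(\sum_{r\lambda^d<k_+}\mu_P(r\lambda^d)\lambda^{-\theta d}-C\varepsilon\Big)+O(1).$$
Here $\varepsilon$ is the slack in the growth estimates following (H4). It can be made arbitrarily small by decreasing $\rho$.

Now go backward from the window to any earlier step. For waits with frequency ratio at most $R$, use those growth estimates. For the finitely many connections between them, and for all stages with larger ratio, use (21). The logarithm increases by at most
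$$N_j\Big(\sum_{r\lambda^d>k_+}\frac{\mu_P(r\lambda^d)}{\lambda^{\theta d}}+\varsigma\sum_{d\ge1}\frac{\mu_Q(r\lambda^d)}{\lambda^{\theta d}}+CR^{-\theta}+C_R\varepsilon\Big)+O(1).$$
The $O(1)$ terms depend on $R$, $\varepsilon$ and the lengths of the connections, but not on $j$ or $J$.

Choose $R$ large, then $\varepsilon$ and $\rho$ small, and finally $j_0$ large. By (14), the slot has size at most $e^{-c_1N_j}$ at every step before its window. The constant $c_1>0$ depends only on the margin in (14).

The argument after the window is the same with time reversed, since the slot ends its window on the stable line.

- The main slot now contains $k_{j-1}$. During the wait $Q_j$ it has decayed with exponent $\varsigma N_j\mu_Q(\lambda^{-1})$.
- The auxiliary slot has decayed during the wait $P_j$ with exponent $N_j\mu_P(q)$. It grows by at most a bounded factor in the rest of its window.

Both statements hold up to errors $C\varepsilon N_j+O(1)$. At all later waits $P_l$ the frequency ratio is below $1$, where $\mu_P=0$. The later waits $Q_{j+d}$ contribute at most
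$$\varsigma N_j\sum_{d\ge1}\mu_Q(\lambda^{-1-d})\lambda^{\theta d}\qquad\text{and}\qquad\varsigma N_j\sum_{d\ge1}\mu_Q(q\lambda^{-d})\lambda^{\theta d}$$
respectively. By (21), the stages with ratio below $1/R$ contribute at most $CN_jR^{\theta-1}$. The other errors are $C_R\varepsilon N_j+O(1)$.

So (15) and (16) again give the bound $e^{-c_1N_j}$, after decreasing $c_1$. Since $N_j\asymp\omega_i^\theta$ for the modes in these slots, (c) follows for a suitable $c_0$.

**Step 4: the fixed point.** Schauder's theorem gives a fixed point. There, by (20) and (22), each step ends at exactly the time, energy and coordinates at which the next one begins. Undoing the sign changes, the steps join into one solution of (18). ∎

## 6. Proof of Theorem 1

**Normalization.** By density, we may assume that $\bar u_0$ and $\bar u_1$ have bounded spectral support. Take $\kappa$ small, as in Proposition 3, and put
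$$\Omega^2=\frac{m(|A^{1/2}\bar u_0|^2)}{1-2\kappa},\qquad\gamma^2=\frac{2\kappa\Omega^2}{m_1},\qquad B=\Omega A^{1/2}.$$
Write $A^{1/2}u=\gamma\mathsf x$ and $u'=\gamma\Omega\,\mathsf y$. Let $(\mathsf x_*,\mathsf y_*)$ correspond to $(\bar u_0,\bar u_1)$. Equation (1) becomes
$$\dot{\mathsf x}=B\mathsf y,\qquad\dot{\mathsf y}=-cB\mathsf x-b\,\mathsf y, \tag{23}$$
$$c=1-2\kappa+2\kappa\big(|\mathsf x|^2-|\mathsf x_*|^2\big). \tag{24}$$

By (S), choose $\tilde\omega_i\in\operatorname{spec}B$ with $\tilde\omega_i/\omega_i\to1$. Choose unit vectors $\mathsf e_i$ whose spectral support for $B$ lies within $e^{-\omega_i^2}$ of $\tilde\omega_i$. When the spectrum is discrete, one can simply take eigenvectors. For $j_0$ large these bands are disjoint from each other, by Proposition 5(ii), and from the support of $(\mathsf x_*,\mathsf y_*)$.

**The map $\mathcal N$.** Given $g\in\mathcal G$ and $|\zeta(0)|\le2$, solve (18) on $[0,\tau]$. If $\tau$ is small in terms of $G$ and $b$, then (19) gives $1/2\le c\le C$, with $C$ absolute. With this coefficient $c$, solve the linear system (23) with data
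$$(\mathsf x_*,\mathsf y_*)+\sum_i\zeta_i(0)\mathsf e_i .$$
Set
$$\mathcal N(g,\zeta(0))(t)=2\kappa\big(|\mathsf x(t)|^2-|\mathsf x_*|^2-|x(t)|^2\big).$$
This function vanishes at $t=0$ and depends continuously on $(g,\zeta(0))$.

The component starting from $(\mathsf x_*,\mathsf y_*)$ has bounded spectral support. Its contribution to the time derivative of $\mathcal N$ is therefore bounded by a constant $G_0$, independent of $G$, $j_0$ and $J$. By Gronwall's inequality, the component in the $i$-th band differs from $\zeta_i(t)\mathsf e_i$ by at most $e^{C\omega_i-\omega_i^2}$. So for $j_0$ large, the bands together contribute at most $1$ to that derivative.

With $G=G_0+1$, the map $\mathcal N$ takes values in $\mathcal G$. Apply Proposition 6 with $\tau<\delta$. The identity $g=\mathcal N(g,\zeta(0))$ is exactly (24). For every $J$ we thus obtain a solution $u^J$ of (1) with data
$$u^J(0)=\bar u_0+\gamma\sum_ix_i(0)A^{-1/2}\mathsf e_i,\qquad(u^J)'(0)=\bar u_1+\gamma\Omega\sum_iy_i(0)\mathsf e_i .$$

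**The limit $J\to\infty$.** Pass to a subsequence along which every $\zeta_i^J(0)$ and every $t_n^J$ converges. The limiting times satisfy $t_{n+1}-t_n\asymp1/k_j$ in stage $j$. They increase to some $T\in(0,\tau/2]$.

Fix $n$. Up to step $n$, all but a fixed finite number of slots have not yet reached their windows. By (c) and Step 1 of Proposition 6, the corresponding bands have size at most $C\exp(-c_0\omega_i^\theta)$ on $[0,t_n^J]$. The coefficients $c^J$ are uniformly Lipschitz there.

A further subsequence of $(u^J,(u^J)')$ therefore converges in every $D(A^s)\times D(A^s)$, locally uniformly on $[0,T)$. The limit $u$ solves (1) and has the stated regularity.

Assertion 1 follows from (c) at $n=0$. Assertion 2 holds for small $\kappa$, because $|\zeta(0)|\le2$, $\Omega$ is bounded, and $\gamma=O(\sqrt\kappa)$.

Finally, let $t$ lie in stage $j$. The energy $\mathcal E_g$ is close to $1-\kappa$, and the dormant modes carry only $O(\rho^2)$ of it. So the component of $(A^{1/2}u,u')$ at frequencies comparable to $k_j$ has norm bounded below, independently of $j$. This rules out a strong limit at $T$ and gives
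$$|A^{s+1/2}u(t)|+|A^su'(t)|\ge C_s^{-1}k_j^{2s}.$$
The time $T-t$ is at least the duration of stage $j+1$, which is comparable to $k_j^{\theta-1}$. Hence $k_j\ge C^{-1}(T-t)^{-1/(1-\theta)}$, and assertion 3 follows. ∎
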